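\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{mthm}{Theorem}
\newtheorem{mcor}{Corollary}
\newtheorem{mrem}{Remark}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newenvironment{pf}{\par\noindent\textbf{Proof.}}{\hfill$\Box$\par\medskip}

\begin{document}

\title{\bf The dimension of harmonic measure on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega$ be any domain in $\R^n$, $n\geq 3$, and let $\omega$ be its harmonic measure. We prove that
$$ \dim \omega < n-\frac57 . $$
Bishop conjectured that the supremum of $\dim\omega$ over all domains is $n-\frac{1}{n-1}$. Thus his upper bound holds for every $n\geq 3$, and it is sharp for none.

We work with the integral equation
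$$ u(x)=1-\int G(x,y)\,d\mu(y) $$
satisfied by the Kelvin transform of the Green's function, where $G$ is the Newtonian kernel. As in the {\em method of moving planes in integral forms}, we compare the solution at a point and at its mirror image. This bounds $|\nabla u|^2/u$, whose integral detects the dimension. We also bound the dimension in terms of the Lebesgue density of the domain.
\end{abstract}

\section{Introduction}

The harmonic measure $\omega$ of a domain $\Omega\subset\R^n$ with pole $x^0\in\Omega$ is the distribution of the point at which Brownian motion started at $x^0$ first leaves $\Omega$. If $\Omega$ is unbounded, we ignore the mass that escapes to infinity. The dimension of $\omega$ is
$$ \dim\omega=\inf\{\dim_H S \mid S \mbox{ is a Borel set and } \omega(\R^n\setminus S)=0\}, $$
where $\dim_H$ denotes Hausdorff dimension. Bourgain's constant is
$$ b_n=n-\sup_{\Omega\subset\R^n}\dim\omega . $$

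In the plane, Makarov \cite{Ma} proved that $\dim\omega=1$ for simply connected domains, and Jones and Wolff \cite{JW} proved that $\dim\omega\leq1$ for all domains. Hence $b_2=1$. For $n\geq3$, Bourgain \cite{Bo} showed that $b_n>0$, while the snowflakes of Wolff \cite{Wo} show that $b_n<1$ (see also \cite{LVV}). Bishop \cite{Bi} conjectured that
\begin{equation}\label{bishop}
b_n=\frac{1}{n-1};
\end{equation}
see \cite{BG} for this formulation. In $\R^3$ the conjectured optimal bound is therefore $\dim\omega\leq 5/2$. The best explicit estimates known to us are those of Badger and Genschaw \cite{BG}, who refined Bourgain's argument to obtain
$$ b_3\geq 10^{-15},\qquad b_4\geq 2\times10^{-26},\qquad b_n\geq \frac{c\,n^{-2n(n-1)}}{\log n}. $$

In this paper, we bound $b_n$ from below by a constant that does not depend on $n$. We assume $n\geq3$ throughout. The lower local dimension of a measure $\nu$ is
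$$ d_\nu(y)=\liminf_{r\to0}\frac{\log\nu(B_r(y))}{\log r}. $$
Let $\xi_n$ be the unique root in $(0,1)$ of
\begin{equation}\label{root}
\Big(1+\frac{\xi}{n-1}\Big)^n+\frac{n-2}{n-1}\,\xi=2,
\qquad\mbox{and set}\qquad \beta_n=\frac{2-2\xi_n}{2-\xi_n}.
\end{equation}

The main result is the following.

\begin{mthm}\label{mthm1}
Let $\Omega$ be any domain in $\R^n$. Then $d_\omega(y)\leq n-\beta_n$ for $\omega$-a.e.\ $y$. Consequently,
$$ \dim\omega\leq n-\beta_n . $$
\end{mthm}

\begin{mcor}\label{mcor1}
For every $n\geq3$, we have $b_n>5/7$. Moreover, $b_3>8/11$. Hence the inequality $\dim\omega\leq n-\frac1{n-1}$ holds for every domain in $\R^n$, and the equality (\ref{bishop}) is false for every $n\geq3$.
\end{mcor}

\begin{mrem}
i) Nothing is assumed about $\partial\Omega$. It may be irregular for the Dirichlet problem, and it may have positive volume.

ii) Numerically, $\beta_3=0.728\ldots$, so that $\dim\omega<2.272$ in $\R^3$. As $n\to\infty$, $\beta_n\to0.715\ldots$.

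iii) We do not determine $b_n$. By Corollary \ref{mcor1} and Wolff's examples, it lies strictly between $5/7$ and $1$.
\end{mrem}

We next consider how the dimension depends on the volume that the domain occupies near a boundary point. The upper density of a measurable set $D$ is
$$ \theta_D(y)=\limsup_{r\to0}\frac{|D\cap B_r(y)|}{|B_r(y)|}. $$

\begin{mthm}\label{mthm2}
Let $\Omega$ be any domain in $\R^n$. Then
$$ d_\omega(y)\leq n-2+2\,\theta_\Omega(y)\quad\mbox{ for $\omega$-a.e. } y . $$
\end{mthm}

\begin{mcor}\label{mcor2}
If $\theta_\Omega\leq1/2$ at $\omega$-a.e.\ point, then $\dim\omega\leq n-1$.
\end{mcor}

\begin{mrem}
Equality holds in Theorem \ref{mthm2} and Corollary \ref{mcor2} for smooth bounded domains.
\end{mrem}

Our approach shares some features with the work of Chen, Fang, and Yang \cite{CFY} on semilinear equations with the fractional Laplacian. They replace a Dirichlet problem by an integral equation and use a Kelvin transform to gain decay. They then compare $u(x)$ with its value $u(x^\lambda)$ at a reflected point, using inequalities for the kernel as a function of $s=|x-y|^2$. The set where the comparison fails is controlled by an integral estimate. This method of moving planes in integral forms goes back to Chen, Li, and Ou \cite{CLO}.

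Here there is no symmetry to prove, and we let the plane depend on the point. We move it away from $x$ until it reaches the zero set of the linear approximation of $u$ at $x$. Since $u(x^\lambda)\geq0$, the convexity of the kernel in $s$ gives, after a regularization at scale $\e$,
\begin{equation}\label{chain}
\frac{|\nabla u(x)|^2}{u(x)}\leq 2\Lambda(x)\leq\frac{2}{|S^{n-1}|}\int\frac{d\mu(y)}{(|x-y|^2+\e^2)^{n/2}} ,
\end{equation}
where $\Lambda(x)$ is the least opening of a paraboloid that touches $u$ from above at $x$.

The rest of the argument is, in outline, as follows. Suppose that $\mu$ has mass one and dimension $n-b$. Then $u$ vanishes to order $2-b$, and the integral of the left side of (\ref{chain}) grows like $(2-b)\log(1/\e)$. On the other hand, $\Lambda\leq C\e^{-b}$ by (\ref{chain}), and the set $\{\Lambda>1/t\}$ has volume at most $t$. So the integral of $2\Lambda$ grows at most like $2b\log(1/\e)$. This leads to $b\geq2/3$. Keeping a Jacobian term in the volume estimate improves $2/3$ to $\beta_n$.

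Several ingredients come from elsewhere. The volume estimate uses the Alexandrov--Bakelman--Pucci method of sliding paraboloids, as in Cabr\'e \cite{Ca} and Savin \cite{Sa}. The first inequality in (\ref{chain}) is a form of Glaeser's inequality \cite{Gl}. Integrating the logarithm of the gradient against harmonic measure is an idea of Carleson \cite{Car}, Makarov \cite{Ma}, and Jones and Wolff \cite{JW}. A pointwise gradient estimate for the capacitary potential is also the starting point of Deng's recent proof \cite{De} of a conjecture of P\'olya and Szeg\H{o}.

Section 2 derives the integral equation and inequality (\ref{chain}). Section 3 relates the dimension to the integral of $|\nabla u|^2/u$. Theorem \ref{mthm1} and Corollary \ref{mcor1} are proved in Section 4, and Theorem \ref{mthm2} and Corollary \ref{mcor2} in Section 5.

\section{The Integral Equation}

\subsection{The Kelvin Transform}

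Let $\sigma=|S^{n-1}|$, and write
$$ k(s)=\frac{s^{1-n/2}}{(n-2)\sigma},\qquad G(x,y)=k(|x-y|^2). $$
We use two classical results.

\begin{pro}[see {\cite[Chapters IV and V]{La}}]\label{pro1}
The measure $\omega$ is supported on $\partial\Omega$, has mass at most one, and does not charge polar sets. Moreover,
$$ \int G(x,y)\,d\omega(y)\leq G(x,x^0),\qquad x\in\R^n, $$
with equality at every point of $\R^n\setminus\Omega$ outside a polar set. Polar sets have Lebesgue measure zero.
\end{pro}

\begin{pro}[see {\cite[Chapters 2 and 10]{Fa}}]\label{pro2}
If $\nu$ is a finite Borel measure on $\R^n$ and $d\geq 0$, then $\{y\mid d_\nu(y)\leq d\}$ is a Borel set of Hausdorff dimension at most $d$.
\end{pro}

We may assume that $x^0=0$. Let $x^*=x/|x|^2$, and let $\mu$ be the image of the measure $(n-2)\sigma|y|^{2-n}d\omega(y)$ under $y\mapsto y^*$. Since $\partial\Omega$ is a positive distance from the origin, $\mu$ is finite and has compact support. Define
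\begin{equation}\label{ie}
u(x)=1-\int G(x,y)\,d\mu(y),\qquad D=\{x\mid u(x)>0\}.
\end{equation}
From $|x^*-y^*|=|x-y|/(|x||y|)$, we obtain
$$ u(x^*)=1-\frac{1}{G(x,0)}\int G(x,y)\,d\omega(y),\qquad x\neq0 . $$
By Proposition \ref{pro1}, and by upper semicontinuity at the origin,
\begin{equation}\label{cond}
0\leq u\leq1\ \mbox{ in }\R^n,\qquad u=0\quad \mu\mbox{-a.e.}
\end{equation}
Also, $D$ is contained in $(\Omega\setminus\{0\})^*$ up to a set of Lebesgue measure zero.

Away from the origin, the inversion is a conformal diffeomorphism, and the weight $|y|^{2-n}$ is positive and continuous. Hence the null sets of $\omega$ and $\mu$ correspond, and
\begin{equation}\label{transfer}
d_\mu(y^*)=d_\omega(y),\qquad \theta_D(y^*)\leq\theta_\Omega(y),\qquad y\in\partial\Omega .
\end{equation}
From now on, $\mu$ is any finite positive measure with compact support for which (\ref{ie}) and (\ref{cond}) hold. Integrals without an indicated measure are taken with respect to $dx$.

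\subsection{Properties of the Kernel}

For $0<\e<1$, set $L=\log(1/\e)$ and
$$ u_\e(x)=1-\int k(|x-y|^2+\e^2)\,d\mu(y),\qquad
A_\e(x)=\frac1\sigma\int\frac{d\mu(y)}{(|x-y|^2+\e^2)^{n/2}} . $$
The function $u_\e$ is smooth, $u\leq u_\e\leq1$, and $u_\e$ decreases to $u$ as $\e\to0$.

\begin{lem}\label{lem1}
(i) We have $\Delta u_\e\geq0$ and $\partial_\e u_\e=\e A_\e$. For $\vp\in C_0^\infty(\R^n)$,
$$ \int\vp\,\Delta u_\e\to\int\vp\,d\mu\quad\mbox{ as }\e\to0 . $$

(ii) We have $\int|\nabla u_\e|^2\leq\mu(\R^n)$. Moreover, $u\in H^1_{loc}(\R^n)$, $\Delta u=\mu$, and $\nabla u=0$ a.e.\ outside $D$.

(iii) For $\vp\in C_0^\infty(\R^n)$, uniformly in $y$ and $\e$,
\begin{equation}\label{logint}
\frac1\sigma\int\frac{\vp(x)\,dx}{(|x-y|^2+\e^2)^{n/2}}=\vp(y)L+O(1).
\end{equation}
\end{lem}

\begin{pf}
(i) Put $s=|x-y|^2+\e^2$. Since $k'(s)=-s^{-n/2}/(2\sigma)$, we have $\partial_\e u_\e=\e A_\e$ and
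\begin{equation}\label{grad}
\nabla u_\e(x)=\frac1\sigma\int\frac{x-y}{s^{n/2}}\,d\mu(y),\qquad
\Delta u_\e(x)=\frac{n\e^2}{\sigma}\int\frac{d\mu(y)}{s^{n/2+1}} .
\end{equation}
The last expression is the convolution of $\mu$ with an approximate identity, because $n\int_0^\infty r^{n-1}(1+r^2)^{-n/2-1}dr=1$.

(ii) At infinity, $1-u_\e=O(|x|^{2-n})$ and $\nabla u_\e=O(|x|^{1-n})$. Hence
$$ \int|\nabla u_\e|^2=\int(1-u_\e)\Delta u_\e\leq\mu(\R^n). $$
Letting $\e\to0$ gives $u\in H^1_{loc}$ and $\Delta u=\mu$. The gradient of a Sobolev function vanishes a.e.\ on its zero set.

(iii) The region $|x-y|\geq1$ contributes $O(1)$. In $B_1(y)$, use $|\vp(x)-\vp(y)|\leq C|x-y|$ and
\begin{equation}\label{radial}
\int_0^1\frac{r^{n-1}\,dr}{(r^2+\e^2)^{n/2}}=L+O(1).
\end{equation}
\end{pf}

\subsection{Moving the Plane}

Fix $0<b<2$, and let $\gamma=2-b$. We shall work with the functions
$$ v=u_\e+\e^\gamma,\qquad P=\frac{|\nabla v|^2}{v}, $$
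and
$$ \Lambda(x)=\sup_{z\neq0}\frac{2\,[\,v(x+z)-v(x)-\nabla v(x)\cdot z\,]}{|z|^2}. $$
Note that $0<v\leq2$ and that $\Lambda$ is lower semicontinuous. Let $e=\nabla v/|\nabla v|$ where $\nabla v\neq0$, and let $e$ be the first coordinate vector elsewhere. Denote the second derivative of $v$ in this direction by
$$ h=e\cdot(\nabla^2v)\,e . $$

\begin{lem}\label{lem2}
At every point of $\R^n$,
\begin{equation}\label{mp}
P\leq2\Lambda\leq2A_\e ,\qquad -(n-1)\Lambda\leq h\leq\Lambda .
\end{equation}
The inequality $P\leq 2\Lambda$ is strict wherever $P>0$.
\end{lem}

\begin{pf}
Let $s=|x-y|^2+\e^2$ and $s'=|x+z-y|^2+\e^2$. Since $k$ is convex,
$$ k(s)-k(s')\leq-k'(s)(s'-s)=\frac{2z\cdot(x-y)+|z|^2}{2\sigma s^{n/2}} . $$
Integrating against $\mu$ and using (\ref{grad}), we get
$$ v(x+z)-v(x)\leq\nabla v(x)\cdot z+\frac12A_\e(x)|z|^2 . $$
Thus $\Lambda\leq A_\e$. Letting $|z|\to\infty$ in the definition of $\Lambda$ shows that $\Lambda\geq0$.

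Suppose now that $\nabla v(x)\neq0$. For $\lambda>0$, the reflection of $x$ in the plane
$$ T_\lambda=\{y\mid (x-y)\cdot e(x)=\lambda\} $$
is $x^\lambda=x-2\lambda e(x)$, and
$$ 0<v(x^\lambda)\leq v(x)-2\lambda|\nabla v(x)|+2\lambda^2\Lambda(x). $$
Stop the plane at $\lambda=v(x)/|\nabla v(x)|$. The right side is then $v(x)\,(2\Lambda(x)/P(x)-1)$, so $P(x)<2\Lambda(x)$.

Finally, letting $z\to0$ gives $\nabla^2v\leq\Lambda I$. Since $\Delta v\geq0$, all eigenvalues of $\nabla^2v$ lie in $[-(n-1)\Lambda,\Lambda]$.
\end{pf}

\section{Estimates on a Set of Large Dimension}

In this section, we assume that there is a compact set $E$ such that
\begin{equation}\label{H}
\begin{array}{c}
m:=\mu(E)>0,\qquad u=0\ \mbox{ on }E,\\[1mm]
\mu(B_r(y))\leq C_0\,r^{n-b}\ \mbox{ for all }y\in E\mbox{ and }r>0 .
\end{array}
\end{equation}
Every Borel set of positive $\mu$-measure on which $d_\mu>n-b$ contains such a set. Indeed, $\sup_{r>0}r^{b-n}\mu(B_r(y))$ is finite at each of its points, and hence is bounded on a subset of positive measure. One then uses (\ref{cond}) and the inner regularity of $\mu$.

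Given $\eta>0$, choose $\zeta\in C_0^\infty(\R^n)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $E$, such that $\vp=\zeta^2$ satisfies
\begin{equation}\label{cutoff}
\int\vp\,d\mu\leq m+\eta .
\end{equation}
Then $|\nabla\vp|\leq C\sqrt\vp$. The constants below may depend on $n$, $b$, $\mu$, $E$, $C_0$, and $\vp$, but not on $\e$. We shall always let $\e\to0$ first, and $\eta\to0$ afterwards.

Write $A_\e=A'+A''$, where $A'$ and $A''$ are the contributions of the restrictions of $\mu$ to $E$ and to $\R^n\setminus E$.

\begin{lem}\label{lem3}
Under assumption (\ref{H}), we have
\begin{equation}\label{split}
A'\leq C_1\e^{-b}\ \mbox{ in }\R^n,\qquad \int\vp A''\leq\eta L+C,
\end{equation}
and
\begin{equation}\label{small}
v\leq C\e^\gamma\ \mbox{ on }E .
\end{equation}
\end{lem}

\begin{pf}
If a measure $\nu$ satisfies $\nu(B_r(x))\leq Cr^{n-b}$ for all $r>0$, then
$$ \int\frac{d\nu(y)}{(|x-y|^2+\e^2)^{n/2}}
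\leq\frac{\nu(B_\e(x))}{\e^n}+\sum_{i\geq0}\frac{\nu(B_{2^{i+1}\e}(x))}{(2^i\e)^n}\leq C\e^{-b}. $$
This applies to $\nu=\mu|_E$ at every $x$, because a ball of radius $r$ that meets $E$ lies in a ball of radius $2r$ centered on $E$. The bound on $A'$ follows. The bound on $A''$ follows from (\ref{logint}) and (\ref{cutoff}).

The same estimate applies to $\nu=\mu$ when $x\in E$. For such $x$, Lemma \ref{lem1} (i) gives
$$ u_\e(x)=u(x)+\int_0^\e rA_r(x)\,dr\leq C\e^{2-b}, $$
which proves (\ref{small}).
\end{pf}

The next lemma is the lower bound used in both theorems.

\begin{lem}\label{lem4}
Under assumption (\ref{H}),
$$ \liminf_{\e\to0}\frac1L\int_D\vp P\geq\frac{\gamma m^2}{m+\eta}. $$
\end{lem}

\begin{pf}
Put $\tau=\e^\gamma$. We first show that
\begin{equation}\label{Q}
Q:=\int\vp\,\frac{|\nabla u|^2}{u+\tau}\leq(m+\eta)\gamma L+C .
\end{equation}
For $0<r<1$, let $w=u_r+\tau$, so that $\tau\leq w\leq2$. The function $H(w)=w+w\log(2/w)$ lies between $0$ and $2$, and $H'(w)=\log(2/w)$. Integration by parts gives
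\begin{eqnarray*}
\int\vp\,\frac{|\nabla w|^2}{w}&=&\int\vp\,\log\frac2w\,\Delta w-\int H(w)\,\Delta\vp\\
&\leq&\log\frac2\tau\int\vp\,\Delta u_r+C .
\end{eqnarray*}
Let $r\to0$ with $\tau$ fixed. By Lemma \ref{lem1} (ii), $\nabla\sqrt w$ converges weakly in $L^2$ to $\nabla\sqrt{u+\tau}$. Lower semicontinuity, Lemma \ref{lem1} (i), and (\ref{cutoff}) now yield (\ref{Q}).

Next, let $\psi=\log(2/v)$. This function is smooth and nonnegative, and $\psi\geq\gamma L-C$ on $E$ by (\ref{small}). Testing $\Delta u=\mu$ with $\vp\psi$, we find
$$ \gamma mL-C\leq\int\vp\psi\,d\mu=\int_D\vp\,\frac{\nabla u\cdot\nabla v}{v}-\int\psi\,\nabla u\cdot\nabla\vp . $$
Here we used that $\nabla u=0$ a.e.\ outside $D$. Since $v\geq u+\tau$,
$$ \frac{|\nabla u\cdot\nabla v|}{v}\leq\frac{|\nabla u|}{\sqrt{u+\tau}}\sqrt P,
\qquad \psi\sqrt{u+\tau}\leq\sqrt v\,\log\frac2v\leq C . $$
By the Cauchy--Schwarz inequality,
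$$ \gamma mL-C\leq\sqrt Q\,\Big[\Big(\int_D\vp P\Big)^{1/2}+C\Big]. $$
Together with (\ref{Q}), this proves the lemma.
\end{pf}

\section{The Dimension Bound in General Domains}

In this section, we obtain the following form of Theorem \ref{mthm1} for the integral equation.

\begin{thm}\label{thm4}
Assume (\ref{ie}) and (\ref{cond}). Then $d_\mu\leq n-\beta_n$ $\mu$-a.e.
\end{thm}

\subsection{Properties of the Contact Sets}

For $t>0$, define
$$ \Gamma_t=\{x\mid\Lambda(x)\leq1/t\},\qquad
J_t(x)=\left\{\begin{array}{ll}\det(I-t\nabla^2v(x)),&x\in\Gamma_t,\\ 0,&x\notin\Gamma_t.\end{array}\right. $$
On $\Gamma_t$, the matrix $I-t\nabla^2v$ is positive semidefinite and has trace at most $n$. Therefore $0\leq J_t\leq1$.

\begin{lem}\label{lem5}
For $0<t\leq1$ and $\vp$ as in Section 3,
$$ \int\vp\,(1-J_t)\leq t\int\vp\,\Delta v+Ct^{3/2}, $$
where $C$ is independent of $t$ and $\e$.
\end{lem}

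\begin{pf}
Let $c\in\R^n$. Since $v$ is bounded, $v(x)-|x-c|^2/(2t)$ attains its maximum at some point $x$. At this point $c=x-t\nabla v(x)$, and for all $z$,
$$ v(x+z)-v(x)\leq\frac{|x+z-c|^2-|x-c|^2}{2t}=\nabla v(x)\cdot z+\frac{|z|^2}{2t}. $$
Hence $x\in\Gamma_t$. This shows that the smooth map $x\mapsto x-t\nabla v(x)$ sends the closed set $\Gamma_t$ onto $\R^n$. By the area formula and Taylor's formula,
\begin{eqnarray*}
\int\vp&\leq&\int\vp(x-t\nabla v(x))\,J_t(x)\,dx\\
&\leq&\int\big(\vp-t\nabla\vp\cdot\nabla v+Ct^2|\nabla v|^2\big)J_t .
\end{eqnarray*}
Let $N=\int\vp(1-J_t)$. Using $\|\nabla v\|_{L^2}\leq C$ and $|\nabla\vp|\leq C\sqrt\vp$, we deduce
\begin{eqnarray*}
N&\leq&t\int\vp\,\Delta v+t\int(1-J_t)\,\nabla\vp\cdot\nabla v+Ct^2\\
&\leq&t\int\vp\,\Delta v+Ct\sqrt N+Ct^2 .
\end{eqnarray*}
Since $\int\vp\,\Delta v\leq\mu(\R^n)$, this first gives $N\leq Ct$. Substituting this bound on the right side gives the lemma.
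\end{pf}

To keep track of the Jacobian, we introduce two polynomials on the interval $[-(n-1),1]$:
$$ \Phi(\xi)=\Big(1+\frac\xi{n-1}\Big)^n-\frac{n\xi}{n-1}, $$
$$ \Psi(\xi)=\Phi(\xi)-\xi\Phi'(\xi)=(1-\xi)\Big(1+\frac\xi{n-1}\Big)^{n-1}. $$
We have $\Phi(0)=1$, $\Phi'(0)=0$, and $\Phi''>0$ in the interior of the interval. Since $\Psi'=-\xi\Phi''$, the function $1-\Psi$ is positive for $\xi\neq0$. Both $\Phi-1$ and $1-\Psi$ are asymptotic to $\Phi''(0)\xi^2/2$ as $\xi\to0$. Hence
\begin{equation}\label{compare}
\Phi(\xi)-1\leq C\,(1-\Psi(\xi)),\qquad -(n-1)\leq\xi\leq1 .
\end{equation}

\begin{lem}\label{lem6}
Let $0<\delta<1$. At every point where $1\leq\Lambda\leq1/\delta$,
$$ \Lambda\,\Phi(h/\Lambda)\leq\int_\delta^1(1-J_t)\,\frac{dt}{t^2}+1+C\,\frac{1-J_\delta}{\delta}. $$
\end{lem}

\begin{pf}
Let $\delta\leq t\leq1/\Lambda$. By (\ref{mp}), $th\in[-(n-1),1]$. Write the positive semidefinite matrix $I-t\nabla^2v$ in an orthonormal basis beginning with $e$. Its first diagonal entry is $1-th$. The other diagonal entries are nonnegative, and their sum is at most $n-1+th$. Hadamard's inequality and the arithmetic--geometric mean inequality give
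\begin{equation}\label{had}
J_t\leq\Psi(th).
\end{equation}
For $t>1/\Lambda$, we have $J_t=0$. Since
$$ \frac{d}{dt}\,\frac{\Phi(th)-1}{t}=\frac{1-\Psi(th)}{t^2}, $$
it follows that
\begin{eqnarray*}
\int_\delta^1(1-J_t)\frac{dt}{t^2}&\geq&\int_\delta^{1/\Lambda}\frac{1-\Psi(th)}{t^2}\,dt+\Lambda-1\\
&=&\Lambda\,\Phi(h/\Lambda)-1-\frac{\Phi(\delta h)-1}{\delta}.
\end{eqnarray*}
By (\ref{compare}) and (\ref{had}), $\Phi(\delta h)-1\leq C(1-J_\delta)$.
\end{pf}

\subsection{The Proof of Theorem \ref{mthm1}}

By (\ref{transfer}) and Proposition \ref{pro2}, it is enough to prove Theorem \ref{thm4}.

Suppose that it fails. Then for some $b$ with $0<b<\beta_n<1$, we have $d_\mu>n-b$ on a set of positive measure. Thus (\ref{H}) holds, and we use the notation of Section 3. For small $\e$, set
$$ \delta=\frac{\e^b}{2C_1}<1,\qquad S=\{x\in\Gamma_\delta\mid P(x)>2\}. $$
By Lemma \ref{lem1} (i) and (\ref{cutoff}),
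\begin{equation}\label{mass}
\log\frac1\delta\int\vp\,\Delta v\leq b(m+\eta)L+o(L).
\end{equation}

The proof has four steps. In the first three, we estimate the integrals over $S$ of $P$, of $\Lambda\Phi(h/\Lambda)$, and of $P-2h$. In the last, we combine these estimates by convexity.

\medskip
\emph{Step 1.} Outside $\Gamma_\delta$, (\ref{split}) gives $A'\leq1/(2\delta)<\Lambda/2$. Since $\Lambda\leq A'+A''$ by Lemma \ref{lem2}, we have $\Lambda\leq2A''$ there. Consequently,
\begin{equation}\label{bad}
\int_{\R^n\setminus\Gamma_\delta}\vp\Lambda\leq2\eta L+C .
\end{equation}
Now $P\leq2\Lambda$ everywhere, and $P\leq2$ on $\Gamma_\delta\setminus S$. Hence Lemma \ref{lem4} and (\ref{bad}) imply
\begin{equation}\label{s1}
\int_S\vp P\geq\Big(\frac{\gamma m^2}{m+\eta}-4\eta\Big)L-o(L).
\end{equation}

\medskip
\emph{Step 2.} On $S$, Lemma \ref{lem2} gives $1<\Lambda\leq1/\delta$. Multiply the inequality of Lemma \ref{lem6} by $\vp$ and integrate over $S$. Its right side is nonnegative, so on that side we may integrate over $\R^n$ instead. By Lemma \ref{lem5},
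$$ \int_S\vp\,\Lambda\,\Phi(h/\Lambda)\leq\int_\delta^1\Big(t\int\vp\,\Delta v+Ct^{3/2}\Big)\frac{dt}{t^2}+C . $$
In view of (\ref{mass}),
\begin{equation}\label{s2}
\int_S\vp\,\Lambda\,\Phi(h/\Lambda)\leq b(m+\eta)L+o(L).
\end{equation}

\medskip
\emph{Step 3.} Differentiating $P$, we obtain
$$ \nabla v\cdot\nabla P=\frac{2h|\nabla v|^2}{v}-\frac{|\nabla v|^4}{v^2}=-P\,(P-2h). $$
Let
$$ F=\log\max\{1,\min\{P/2,1/\delta\}\},\qquad W=\{x\mid 2<P(x)<2/\delta\}. $$
The function $F$ is locally Lipschitz. Its gradient equals $\nabla P/P$ on $W$ and vanishes a.e.\ elsewhere. Therefore
$$ \int_W\vp\,(P-2h)=-\int\vp\,\nabla v\cdot\nabla F=\int F\vp\,\Delta v+\int F\,\nabla\vp\cdot\nabla v . $$
Since $0\leq F\leq\log(1/\delta)$ and $\Delta v\geq0$, the first term on the right is bounded by (\ref{mass}). For the second term, we use $F\leq\sqrt P\leq\sqrt{2A_\e}$ and (\ref{logint}):
$$ \Big|\int F\,\nabla\vp\cdot\nabla v\Big|\leq C\Big(\int\vp A_\e\Big)^{1/2}\|\nabla v\|_{L^2}=O(\sqrt L). $$

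By the strict inequality in Lemma \ref{lem2}, $S\subset W$. The set $W\setminus S$ lies outside $\Gamma_\delta$, and $P-2h\geq-2\Lambda$ by (\ref{mp}). Using (\ref{bad}) once more, we conclude that
\begin{equation}\label{s3}
\int_S\vp\,(P-2h)\leq\big(b(m+\eta)+4\eta\big)L+o(L).
\end{equation}

\medskip
\emph{Step 4.} Let
$$ \xi=1-\frac b\gamma=\frac{2-2b}{2-b}\in(0,1). $$
Both $\Psi(\xi)$ and $\Phi'(\xi)$ are positive. The convex function $\Phi$ lies above its tangent line at $\xi$. Hence, on $S$,
\begin{eqnarray*}
2\Lambda\,\Phi(h/\Lambda)&\geq&2\Psi(\xi)\Lambda+2\Phi'(\xi)h\\
&\geq&\big(\Psi(\xi)+\Phi'(\xi)\big)P-\Phi'(\xi)\,(P-2h),
\end{eqnarray*}
where we used $2\Lambda\geq P$. Multiply by $\vp$, integrate over $S$, and insert (\ref{s1}), (\ref{s2}), and (\ref{s3}). After dividing by $L$, we let $\e\to0$ and then $\eta\to0$. Since $m>0$, the result is
$$ 2b\geq\big(\Psi(\xi)+\Phi'(\xi)\big)\gamma-\Phi'(\xi)\,b
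=\gamma\big(\Psi(\xi)+\xi\Phi'(\xi)\big)=\gamma\,\Phi(\xi). $$
Equivalently,
$$ \Phi(\xi)+2\xi\leq2 . $$
The function $\Phi(\xi)+2\xi$ is the left side of the equation in (\ref{root}), and it is strictly increasing on $[0,1]$. Thus $\xi\leq\xi_n$, and
$$ b=\frac{2-2\xi}{2-\xi}\geq\frac{2-2\xi_n}{2-\xi_n}=\beta_n . $$
This contradicts the choice of $b$. Theorems \ref{thm4} and \ref{mthm1} are proved. \hfill$\Box$

\subsection{The Proof of Corollary \ref{mcor1}}

By Theorem \ref{mthm1}, $b_n\geq\beta_n$. For $0\leq\xi\leq1$, the binomial formula gives
$$ \Phi(\xi)\geq1+\Big(1+\frac1{n-1}\Big)\frac{\xi^2}{2}+\Big(1-\frac1{(n-1)^2}\Big)\frac{\xi^3}{6}
\geq1+\frac{\xi^2}2+\frac{\xi^3}6 . $$
At $\xi=4/9$, this yields
$$ \Phi(\xi)+2\xi\geq1+\frac89+\frac8{81}+\frac{32}{2187}=1+\frac{2192}{2187}>2 . $$
Hence $\xi_n<4/9$ and $\beta_n>5/7$.

For $n=3$ and $\xi=3/7$,
$$ \Phi(\xi)+2\xi=1+2\xi+\frac34\xi^2+\frac18\xi^3=1+\frac{2757}{2744}>2 . $$
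Hence $\xi_3<3/7$ and $\beta_3>8/11$. The remaining assertions follow from $\frac1{n-1}\leq\frac12<\frac57$. \hfill$\Box$

\section{The Dimension Bound in Terms of Density}

In this section, we integrate the outer inequality $P\leq2A_\e$ of Lemma \ref{lem2} over $D$.

\begin{thm}\label{thm5}
Assume (\ref{ie}) and (\ref{cond}). Then $d_\mu\leq n-2+2\theta_D$ $\mu$-a.e.
\end{thm}

\begin{pf}
Suppose not. Then there are rational numbers $\theta$ and $\gamma$ such that
$$ 2\theta_D(y)<2\theta<\gamma<d_\mu(y)-n+2 $$
on a set of positive $\mu$-measure. By Theorem \ref{thm4}, $\gamma<2$. Put $b=2-\gamma\in(0,2)$. Passing to a subset of positive measure, we obtain a compact set $E$ satisfying (\ref{H}) and a number $0<r_0<1$ such that
\begin{equation}\label{dens}
|D\cap B_r(y)|\leq\theta\,|B_r(y)|,\qquad y\in E,\quad 0<r\leq r_0 .
\end{equation}

Let $y\in E$. The superlevel sets of $x\mapsto(|x-y|^2+\e^2)^{-n/2}$ are balls centered at $y$. Therefore (\ref{dens}) and (\ref{radial}) give
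$$ \frac1\sigma\int_{D\cap B_{r_0}(y)}\frac{dx}{(|x-y|^2+\e^2)^{n/2}}\leq\theta L+C . $$
Outside $B_{r_0}(y)$, the integrand is at most $r_0^{-n}$. Integrating in $y$ over $E$, we obtain $\int_D\vp A'\leq\theta mL+C$. By Lemma \ref{lem2} and (\ref{split}),
$$ \int_D\vp P\leq2\int_D\vp\,(A'+A'')\leq2(\theta m+\eta)L+C . $$
Lemma \ref{lem4} now implies
$$ \frac{\gamma m^2}{m+\eta}\leq2(\theta m+\eta). $$
Letting $\eta\to0$, we get $\gamma\leq2\theta$, a contradiction.
\end{pf}

Theorem \ref{mthm2} follows from Theorem \ref{thm5} and (\ref{transfer}). Corollary \ref{mcor2} then follows from Proposition \ref{pro2}.

\end{document}
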